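\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ROLBP}{\mathsf{ROLBP}}
\newcommand{\SROLBP}{\mathsf{SROLBP}}
\newcommand{\WROLBP}{\mathsf{WROLBP}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Cond}{\mathsf{Cond}}
\newcommand{\pre}{\mathsf{Pre}}
\newcommand{\post}{\mathsf{Post}}
\newcommand{\bias}{\mathsf{bias}}
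\newcommand{\out}{\mathsf{out}}
\newcommand{\supp}{\mathsf{supp}}

\title{Exponential Hardness for General Read-Once Linear Branching Programs and Local Affine Condensers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear branching program queries parities of its input, and it is read-once if the queries on each path are linearly independent. Gryaznov, Pudl\'ak, and Talebanfard (CCC'22) proposed this model together with two restrictions of it, called strongly and weakly read-once. Affine extractors with additional properties have since given exponential lower bounds for the first restriction and, recently, for the second (Li and Zhong, 2026). To our knowledge, no superpolynomial lower bound for an explicit function was known in the model itself.

We prove exponential lower bounds for all read-once linear branching programs.
\begin{itemize}
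\item The zero set of any affine extractor for entropy $n/2$, with $m$ output bits and error $2^{-m-1}$, requires size $\Omega(2^m)$. Neither directionality nor non-malleability is needed.
\item An explicit CNF of constant width with $O(n)$ clauses requires size $2^{\Omega(n)}$. Li and Zhong (CCC'24) asked whether $\AC^0$ contains a function that is hard for strongly read-once programs. This answers the question in the worst case, for the unrestricted model.
\end{itemize}
The main tool for the second result is a deterministic condenser for affine sources in $\NC^0$. It is built from monotone expanders and raises any constant entropy rate to a rate arbitrarily close to $1$. It also yields explicit affine extractors of linear circuit size for every constant entropy rate, with linear output length and exponentially small error.
\end{abstract}

\tableofcontents

\section{Introduction}

Read-once branching programs and parity decision trees are two basic models for which exponential lower bounds are known. The former can merge computations but read only single bits. The latter can read any parity but never merge. Motivated by circuits with parity gates and by resolution over parities, Gryaznov, Pudl\'ak, and Talebanfard \cite{GPT22} introduced a model with both abilities.

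\begin{definition}[Linear branching program \cite{GPT22}]
A \emph{linear branching program} on $\F_2^n$ is a directed acyclic graph with one source, an accepting sink, and a rejecting sink. Each non-sink node $v$ carries a linear form $\ell_v$, its \emph{query}, and has two outgoing edges labeled $0$ and $1$. An input $x$ starts at the source and leaves each node $v$ along the edge labeled $\ell_v(x)$. The program outputs $1$ if $x$ arrives at the accepting sink and $0$ otherwise. Its \emph{size} is the number of non-sink nodes.
\end{definition}

\begin{definition}[Read-once linear branching program \cite{GPT22}]
A linear branching program is \emph{read-once} (an $\ROLBP$) if the queries along every path are linearly independent. We write $\ROLBP(f)$ for the least size of such a program computing $f$.
\end{definition}

Equivalently, no input ever leads to a query whose answer follows from the previous answers. The lower bounds proved so far assume more. Let $\pre_v$ be the span of the queries on \emph{all} paths to $v$, not counting $\ell_v$, and let $\post_v$ be the span of all queries in the subprogram at $v$.

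\begin{definition}[Two restrictions \cite{GPT22}]
A program is \emph{weakly read-once} (a $\WROLBP$) if $\ell_v\notin\pre_v$ at every non-sink node $v$. It is \emph{strongly read-once} (an $\SROLBP$) if $\pre_v\cap\post_v=\{0\}$ at every non-sink node $v$.
\end{definition}

Every $\SROLBP$ is a $\WROLBP$, and every $\WROLBP$ is an $\ROLBP$. Hard functions for the two restrictions come from affine extractors.

\begin{definition}[Affine extractor]
An \emph{affine source} of entropy $k$ is the uniform distribution on a $k$-dimensional affine subspace of $\F_2^n$. A function $\Ext:\F_2^n\to\F_2^m$ is an \emph{affine extractor} for entropy $k$ with error $\eps$ if $\Ext(X)$ is within statistical distance $\eps$ of uniform for every affine source $X$ of entropy at least $k$.
\end{definition}

The paper \cite{GPT22} strengthened this notion to \emph{directional} affine extractors, and used them to prove average-case hardness $2^{n/3-o(n)}$ for $\SROLBP$s. Chattopadhyay and Liao \cite{CL23} raised the size bound to $2^{n-o(n)}$ using sumset extractors. Li and Zhong \cite{LZ24} obtained size $2^{n-o(n)}$ together with correlation $2^{-n^{\Omega(1)}}$. They asked for hardness against $\WROLBP$s, and for a function in $\AC^0$ with strong hardness against $\SROLBP$s. They recently settled the first question \cite{LZ26}, showing that directional and non-malleable affine extractors have correlation $2^{-\Omega(n)}$ with $\WROLBP$s of size $2^{\Omega(n)}$.\footnote{Two neighboring lines of work concern other problems. Lower bounds for resolution over parities, now known without any restriction \cite{Bra26}, are about finding a falsified clause. The read-once parity branching programs of \cite{Vol26} query single bits and count accepting paths modulo $2$.}

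In both restricted models, one may assume that all paths to a node have the same query space \cite{GPT22}. The inputs reaching that node then form cosets of a single subspace, and directional extractors are designed to compare such cosets. A general $\ROLBP$ has no such structure. For example, view the input as a polynomial of degree less than $2k$ over a field of characteristic $2$ with at least $4k$ elements. Reserve two evaluation points for each of $2k$ rounds, and let the current state decide which of the two is queried. Every such program is read-once. However, $\pre_v$ can be the whole space after only $k$ rounds. As far as we know, no superpolynomial lower bound on $\ROLBP(f)$ was known for any explicit $f$.

\subsection{Our Results}

We prove an exponential lower bound in the unrestricted model, for a function of very low complexity.

\begin{theorem}\label{thm:main}
There are constants $k\in\mathbb N$ and $c>0$ and an explicit family of $k$-CNFs $f_n:\F_2^n\to\{0,1\}$, with each variable in at most $k$ clauses, such that for all sufficiently large $n$,
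\[
\ROLBP(f_n)>2^{cn}.
\]
Moreover, suppose an $\ROLBP$ of size at most $2^{cn}$ accepts at least a $2^{-cn}$ fraction of $f_n^{-1}(1)$. Then it accepts at least $2^{cn}\,|f_n^{-1}(1)|$ inputs in total.
\end{theorem}

Thus depth-two $\AC^0$ already contains a function that is exponentially hard for all three models. For ordinary read-once branching programs, CNFs of hardness $2^{\Omega(n)}$ were given by Glinskih and Itsykson \cite{GI17}, but theirs define affine subspaces and are easy with parity queries. Note also that an ordinary branching program of size $O(n)$ can compute $f_n$ while reading each variable at most $k$ times. So allowing a constant number of reads can save exponentially more than allowing parity queries.

The bounds in this paper concern exact computation and the one-sided approximation stated above. We do not prove a correlation bound under the uniform distribution, and our constant $c$ is small. In these two respects the results of \cite{LZ24,LZ26} remain stronger within their restricted models.

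Theorem~\ref{thm:main} rests on a general criterion.

\begin{definition}[Spread source]
A random variable $Z$ on $\F_2^n$ is \emph{$C$-spread} if $\Pr[Z\in W]\le C\,2^{-r}$ for every $r\le\lceil n/2\rceil$ and every affine subspace $W$ of codimension $r$.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $Z$ be $C$-spread and let $U_n$ be uniform on $\F_2^n$. Every $\ROLBP$ $P$ of size $s$ satisfies
\[
\Pr[P(Z)=1]^2\le C^2\,(s+1)\,\Pr[P(U_n)=1].
\]
\end{theorem}

\begin{corollary}\label{cor:ext}
Let $\Ext:\F_2^n\to\F_2^m$ be an affine extractor for entropy $\lfloor n/2\rfloor$ with error $2^{-m-1}$, and let $f$ be the indicator of $\Ext^{-1}(0^m)$. Then $\ROLBP(f)\ge 2^{m-4}-1$.
\end{corollary}

Explicit extractors with these parameters and $m=\Omega(n)$ are obtained by truncating those of \cite{Bou07,Li11}. Hence an exponential bound for a function in $\mathsf P$ already follows from Corollary~\ref{cor:ext}. To reach CNFs, we replace the extractor by a map in which each output bit reads a constant number of input bits. Such a map cannot be an extractor, since fixing a few inputs fixes an output. We show that it can be a very good condenser.

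\begin{theorem}\label{thm:cond}
For all $\delta,\eps\in(0,1/2]$ there are integers $L\ge 8$ and $k$ such that for all sufficiently large $m$ there is an explicit map $\Cond:\F_2^{Lm}\to\F_2^m$ with the following properties.
\begin{enumerate}
\item Each output bit depends on at most $k$ input bits, and each input bit affects at most $k$ output bits.
\item For every affine source $X$ of entropy at least $\delta Lm$, there is a set $\Gamma\subseteq[m]$ with $|\Gamma|\ge(1-\eps)m$ such that for every $\lambda\in\F_2^m$,
\[
\bigl|\E(-1)^{\langle\lambda,\Cond(X)\rangle}\bigr|\le\eps^{|\supp(\lambda)\cap\Gamma|}.
\]
\item For every such $X$ and every $y\in\F_2^m$, we have $\Pr[\Cond(X)=y]\le 2^{-(1-3\eps)m}$.
\end{enumerate}
\end{theorem}

The condenser also has a consequence for general circuits. The $3.1n-o(n)$ lower bound of \cite{LY22} holds for affine extractors of sublinear entropy. The next theorem shows that at any constant entropy rate, being an affine extractor cannot imply a superlinear bound.

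\begin{theorem}\label{thm:linear}
For every constant $\delta>0$ there is an explicit family of affine extractors for entropy $\delta n$, with $\Omega(n)$ output bits and error $2^{-\Omega(n)}$, computed by fan-in two circuits of size $O(n)$.
\end{theorem}

\subsection{Overview of the Techniques}

\paragraph{Hardness from spread sources.}
Cut the program after $n/2$ queries and consider a node $v$ on the cut. Let $\alpha_v$ be the probability that a uniform input reaches $v$, and let $\beta_v$ be the probability that the subprogram at $v$ accepts it. Since the queries on each path are independent, a uniform input is accepted through $v$ with probability exactly $\alpha_v\beta_v$.

The subspaces defined by different paths may point in unrelated directions, so we never compare them. Each half of the program on its own is a parity decision tree of depth about $n/2$. A spread source is therefore accepted through $v$ with probability at most $C\min(\alpha_v,\beta_v)\le C\sqrt{\alpha_v\beta_v}$. This estimate says nothing about a balanced function. It is strong for a \emph{sparse} function, because few such sets can then not cover the accepted inputs. The argument is a relative of the classical rectangle bounds for characteristic functions of codes \cite{Oko93,BRS93}. Here the accepted set is subspace-evasive in the sense of Pudl\'ak and R\"odl \cite{PR04}.

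\paragraph{Local affine condenser.}
Split the input into a constant number of blocks, and each block into cells of constant size. For any affine source of constant rate, there are two blocks $u<u'$ in which many cells have substantial entropy given all earlier cells. We want each output bit to contain several products $g(\text{cell of }u)\cdot g'(\text{cell of }u')$ of such cells, for suitable constant-size polynomials $g,g'$.

There are two sources of cancellation. First, one cell may be a function of others, so products from the same two blocks may cancel. We prevent this by pairing the cells in \emph{opposite orders}, which makes a certain bilinear form triangular. The monotone expanders of Bourgain and Yehudayoff \cite{Bou09,BY13} supply a constant-size list of order-reversing pairings, one of which matches many useful cells. Echelon bases are used in a similar way to turn monotone expanders into dimension expanders \cite{DS11,DW10}. Dimension expanders in turn underlie the linear somewhere condenser of \cite{LZ24}.

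Second, we do not know the right blocks or the right pairing, so we must add up all the choices, and different choices may cancel. We give the variables of block $u$ a weight $w_u$ that increases with $u$, and we choose the degrees $t,t'$ of $g,g'$ so that
\[
t\,w_u+t'\,w_{u'}=\omega
\]
for one fixed number $\omega$. This equation has many solutions, and each pairing receives its own. Now take $t$ derivatives in directions that vanish before block $u$, and $t'$ derivatives in directions that vanish before block $u'$. A monomial needs weight at least $\omega$ to survive, and at weight exactly $\omega$ it must have exactly these degrees. So the derivatives select one choice and erase all the others.

Separating blocks by their degrees goes back to the affine extractors of \cite{Bou07,Yeh11,Li11} and the evasive sets of \cite{DL12}. Our use of one weighted equation allows any of the choices to be selected while every term stays local.

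\subsection{Organization of the Paper}
Section~\ref{sec:prelim} collects notation and known tools. Section~\ref{sec:criterion} proves the hardness criterion. Section~\ref{sec:cond} constructs the condenser and the linear-size extractor. Section~\ref{sec:cnf} proves Theorem~\ref{thm:main}, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $h[i]$ for the $i$th coordinate of a vector $h$. The set of nonzero coordinates of $\lambda$ is $\supp(\lambda)$. A family of objects is \emph{explicit} if it can be constructed in polynomial time. For a function $p:\F_2^n\to\F_2$, put $\bias_X(p)=|\E(-1)^{p(X)}|$.

\subsection{Derivatives and Bias}

The derivative of $p$ in direction $h$ is $D_hp(x)=p(x+h)+p(x)$. The following inequality is standard; see, e.g., \cite{VW08}.

\begin{lemma}\label{lem:cs}
Let $X$ be uniform on a coset of a subspace $V$, and let $H_1,\dots,H_r$ be subspaces of $V$. Let $h_l$ be uniform in $H_l$, with $X,h_1,\dots,h_r$ independent. Then
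\[
\bias_X(p)^{2^r}\le \E\,(-1)^{D_{h_1}\cdots D_{h_r}p(X)}.
\]
\end{lemma}

\begin{proof}
Since $X+h_1$ is distributed as $X$, Cauchy--Schwarz gives
\[
\bias_X(p)^2\le\E_X\bigl(\E_{h_1}(-1)^{p(X+h_1)}\bigr)^2=\E_{h_1}\E_X(-1)^{D_{h_1}p(X)}.
\]
Raise both sides to the power $2^{r-1}$, apply Jensen's inequality over $h_1$, and use induction for each $D_{h_1}p$.
\end{proof}

\begin{lemma}\label{lem:monomial}
Let $x_A=\prod_{i\in A}x[i]$ and put $h_0=x$. Then
\[
D_{h_1}\cdots D_{h_r}x_A=\sum_\sigma\prod_{i\in A}h_{\sigma(i)}[i],
\]
where $\sigma$ ranges over the maps $A\to\{0,1,\dots,r\}$ whose image contains $[r]$.
\end{lemma}

\begin{proof}
The derivative equals $\sum_{a\in\{0,1\}^r}\prod_{i\in A}\bigl(x[i]+\sum_l a_lh_l[i]\bigr)$. On expanding, the term of a map $\sigma$ occurs $2^j$ times, where $j$ is the number of elements of $[r]$ missed by $\sigma$.
\end{proof}

In particular, if $g$ is a homogeneous multilinear polynomial of degree $t$, then
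\[
\partial g(h_1,\dots,h_t):=D_{h_1}\cdots D_{h_t}g
\]
is a $t$-linear form that does not depend on $x$.

We use three more standard facts over $\F_2$.
\begin{itemize}
\item A bilinear form $B$ of rank $\rho$ has $\E(-1)^{B(h,h')}=2^{-\rho}$ for independent uniform $h,h'$.
\item A nonzero multilinear polynomial of degree at most $t$ equals $1$ on at least a $2^{-t}$ fraction of inputs.
\item If every nonzero parity of an $m$-bit random variable has bias at most $\eta$, then the variable is $2^{m/2}\eta$-close to uniform \cite{Vaz86}.
\end{itemize}

\subsection{Monotone Expanders and Codes}

A partial map $\psi$ from $[b]$ to $[b]$ is \emph{increasing} if $\psi(e)<\psi(e')$ for all $e<e'$ in its domain. Such maps are injective, and are closed under inversion and composition. We write $\psi(I)$ for the image of the part of $I$ on which $\psi$ is defined.

\begin{theorem}[Monotone expanders \cite{Bou09,BY13}]\label{thm:BY}
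There are absolute constants $d_0\in\mathbb N$ and $c_0>0$ such that for every sufficiently large $b$ there are explicit increasing partial maps $\psi_1,\dots,\psi_{d_0}$ from $[b]$ to $[b]$ with
\[
|\psi_1(I)\cup\dots\cup\psi_{d_0}(I)|\ge(1+c_0)|I|\qquad\text{for all } I\subseteq[b]\text{ with }|I|\le b/2 .
\]
\end{theorem}

The next result is needed only for Theorem~\ref{thm:linear}.

\begin{theorem}[Linear-size codes \cite{Spi96}]\label{thm:spielman}
There is a constant $0<\kappa\le1$ such that for every sufficiently large $m$ there is an explicit linear map $\Enc:\F_2^{\lceil\kappa m\rceil}\to\F_2^m$, computed by $O(m)$ XOR gates of fan-in two, that sends every nonzero vector to a vector of weight at least $\kappa m$.
\end{theorem}

\section{Hardness from Spread Sources}\label{sec:criterion}

For a path $p$ in an $\ROLBP$, let $|p|$ be its number of queries. Let $W_p$ be the set of inputs that give the answers prescribed by $p$. The queries are independent, so $W_p$ is an affine subspace of codimension exactly $|p|$. In particular, $|p|\le n$.

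\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $t=\lceil n/2\rceil$. A \emph{prefix} is a path from the source that either has exactly $t$ queries, or has fewer and ends at a sink. Every input follows exactly one prefix. Let $\mathcal V$ be the set of endpoints of prefixes other than the rejecting sink, so that $|\mathcal V|\le s+1$.

For $v\in\mathcal V$, let $\mathcal A_v$ be the set of prefixes ending at $v$. Let $\mathcal B_v$ be the set of paths from $v$ to the accepting sink; if $v$ is that sink, $\mathcal B_v$ consists of the empty path. If $v$ is not a sink, then some path with $t$ queries ends at $v$. Hence every $q\in\mathcal B_v$ has $|q|\le n-t\le t$. Define
\[
\alpha_v=\sum_{p\in\mathcal A_v}2^{-|p|},\qquad \beta_v=\sum_{q\in\mathcal B_v}2^{-|q|}.
\]
The accepting paths of $P$ are exactly the concatenations $pq$ with $v\in\mathcal V$, $p\in\mathcal A_v$ and $q\in\mathcal B_v$, each occurring once. The subspaces $W_{pq}$ are pairwise disjoint and have codimension $|p|+|q|$. Therefore
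\begin{equation}\label{eq:uniform}
\Pr[P(U_n)=1]=\sum_{v\in\mathcal V}\alpha_v\beta_v .
\end{equation}

An accepted input whose prefix ends at $v$ lies both in $\bigcup_{p\in\mathcal A_v}W_p$ and in $\bigcup_{q\in\mathcal B_v}W_q$. All these subspaces have codimension at most $t$. Since $Z$ is $C$-spread, it lies in the first union with probability at most $C\alpha_v$, and in the second with probability at most $C\beta_v$. Thus
\[
\Pr[P(Z)=1]\le C\sum_{v\in\mathcal V}\min(\alpha_v,\beta_v)
\le C\sum_{v\in\mathcal V}\sqrt{\alpha_v\beta_v}
\le C\sqrt{(s+1)\sum_{v\in\mathcal V}\alpha_v\beta_v}.
\]
Together with \eqref{eq:uniform}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
Let $F=\Ext^{-1}(0^m)$. In every affine subspace of dimension at least $\lfloor n/2\rfloor$, including the whole space, $F$ has density between $\frac12 2^{-m}$ and $\frac32 2^{-m}$. Hence the uniform distribution $Z$ on $F$ is $3$-spread. For a program of size $s$ computing $f$, Theorem~\ref{thm:criterion} gives $1\le 9(s+1)\cdot\frac32 2^{-m}$. So $s+1\ge2^{m-4}$.
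\end{proof}

\section{Local Condenser for Affine Sources}\label{sec:cond}

In this section we prove Theorems~\ref{thm:cond} and~\ref{thm:linear}.

\subsection{Building Blocks}

The first lemma will pair the cells of two blocks. Lists of maps may contain repetitions.

\begin{lemma}[Pairing]\label{lem:pair}
For every $\alpha\in(0,1)$ there are $D\in\mathbb N$ and $\gamma\in(0,1)$ such that for every sufficiently large $b$ there is an explicit list $\Psi$ of $D$ increasing partial maps from $[b]$ to $[b]$ with the following property. For all $I,J\subseteq[b]$ of size at least $\alpha b$, some $\psi\in\Psi$ maps at least $\gamma b$ elements of $I$ into $J$.
\end{lemma}

\begin{proof}
Choose $j$ with $(1+c_0)^j\alpha>1$. Let $\Theta$ be the list of all $j$-fold compositions of the identity and the maps of Theorem~\ref{thm:BY}. If $|I'|\ge\alpha b/2$, then $j$ applications of that theorem show that $\bigcup_{\theta\in\Theta}\theta(I')$ has more than $b/2$ elements. So the images of any two sets $I',J'$ of size at least $\alpha b/2$ intersect.

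Let $\Psi$ be the list of all maps $\theta_2^{-1}\circ\theta_1$ with $\theta_1,\theta_2\in\Theta$. It has $D=(d_0+1)^{2j}$ entries, and one of them sends an element of $I'$ into $J'$.

We claim that at least $\alpha b/2$ pairs $(e,\psi)\in I\times\Psi$ have $\psi(e)\in J$. Otherwise, for every such pair delete $e$ from $I$ and $\psi(e)$ from $J$. The remaining sets have size at least $\alpha b/2$ and no map connects them, a contradiction. Averaging over $\psi$ proves the lemma with $\gamma=\alpha/(2D)$.
\end{proof}

The second lemma will distribute the useful pairs over almost all output bits.

\begin{lemma}[Routing]\label{lem:route}
For all $\gamma,\eps\in(0,1)$ there are $R,D'\in\mathbb N$ such that for every sufficiently large $q$ there is an explicit list $\Pi$ of $D'$ partial maps from $[Rq]$ to $[q]$, each at most $R$-to-one, with the following property. For every $M\subseteq[Rq]$ with $|M|\ge\gamma Rq$, some $\pi\in\Pi$ has $|\pi(M)|\ge(1-\eps/2)q$.
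\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pair} on $[q]$ with $\alpha=\min(\gamma,\eps)/2$. This gives a list $\Psi_1$ and constants $D_1,\gamma_1$. Put $R=\lceil2/(\gamma\gamma_1)\rceil$ and identify $[Rq]$ with $[R]\times[q]$. Let $\Pi$ consist of the $D'=D_1^R$ maps $\pi(i,e)=\psi_i(e)$ with $\psi_1,\dots,\psi_R\in\Psi_1$.

Let $M_i=\{e:(i,e)\in M\}$. At least $\gamma R/2\ge1/\gamma_1$ indices $i$ have $|M_i|\ge\gamma q/2$. Go through these indices in turn. As long as at least $\eps q/2$ points of $[q]$ are uncovered, Lemma~\ref{lem:pair} lets us choose $\psi_i$ so that $\psi_i(M_i)$ covers at least $\gamma_1q$ new points. After $\lceil1/\gamma_1\rceil$ such steps nothing would be left, so at some point fewer than $\eps q/2$ points are uncovered. Choose the remaining maps arbitrarily.
\end{proof}

The third lemma supplies the polynomials applied to single cells. It is the usual counting argument for random polynomials on subspaces; compare \cite{CT15}.

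\begin{lemma}[Cell polynomials]\label{lem:inner}
For every $\delta\in(0,1)$ and $d\ge3$ there are $\ell\in\mathbb N$ and homogeneous multilinear polynomials $g_3,\dots,g_d$ on $\F_2^\ell$, with $\deg g_t=t$, such that the following holds. For every subspace $U\subseteq\F_2^\ell$ of dimension at least $\delta\ell/2$ and every $3\le t\le d$, the form $\partial g_t$ is not identically zero on $U^t$.
\end{lemma}

\begin{proof}
Put $a=\lceil\delta\ell/2\rceil$, and take $\ell$ so large that $\binom at>a\ell$ for all $3\le t\le d$. It suffices to treat subspaces of dimension exactly $a$. Choose the coefficients of $g_t$ independently and uniformly.

Fix $U$. It has a basis $v_1,\dots,v_a$ and coordinates $i_1,\dots,i_a$ such that $v_j[i_{j'}]=1$ exactly when $j=j'$. Fix the coefficients of all monomials that use a coordinate outside $\{i_1,\dots,i_a\}$. For a $t$-subset $J\subseteq[a]$, the value $\partial g_t((v_j)_{j\in J})$ is then a constant plus the coefficient of $\prod_{j\in J}x[i_j]$. These $\binom at$ values are independent and uniform, so they all vanish with probability $2^{-\binom at}$. There are at most $2^{a\ell}$ subspaces $U$, and a union bound shows that a suitable $g_t$ exists.
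\end{proof}

The last lemma provides the degrees.

\begin{lemma}[Degrees]\label{lem:degrees}
Let $w_1<\dots<w_N$ be primes, let $T\in\mathbb N$, and put $\omega=(T+6)w_N^2$. For all $u<u'$, the equation $tw_u+t'w_{u'}=\omega$ has at least $T$ integer solutions with $t,t'\ge3$. Each of them satisfies $t+t'\le\omega/2$.
\end{lemma}

\begin{proof}
The number $t'=(\omega-tw_u)/w_{u'}$ is an integer exactly when $t$ lies in one residue class modulo $w_{u'}$. It is at least $3$ whenever $t\le(T+6)w_N-3$. The interval $[3,(T+6)w_N-3]$ contains at least $Tw_{u'}$ integers, and hence at least $T$ members of that class. The last assertion holds because every prime is at least $2$.
\end{proof}

\subsection{The Construction}

The condenser is given in Algorithm~\ref{alg:cond}. Each constant there depends only on $\delta$, $\eps$, and the constants chosen before it. In particular, the number $T$ of types is fixed before the degrees and the cell length are.

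\begin{algorithm}[H]
\caption{$\Cond(x)$}\label{alg:cond}
\smallskip
\textbf{Input:} $x\in\F_2^{Lm}$, where $L$ is defined below.\\
\textbf{Output:} $z\in\F_2^m$.

\noindent\hrulefill

\textbf{Sub-Routines and Parameters:}
\begin{enumerate}
\item Let $N=\lceil8/\delta\rceil$. Let $D,\gamma$ be given by Lemma~\ref{lem:pair} for $\alpha=\delta/4$.
\item Let $R,D'$ be given by Lemma~\ref{lem:route} for $\gamma$ and $\eps$. Let $T=DD'$.
\item Let $w_1<\dots<w_N$ be the first $N$ primes, $\omega=(T+6)w_N^2$, and $d=\lfloor\omega/2\rfloor$.
\item Let $\ell$ and $g_3,\dots,g_d$ be given by Lemma~\ref{lem:inner} for $\delta$ and $d$.
\item Let $K=\lceil2^{2d+2}\ln(1/\eps)\rceil$ and $L=NRK\ell$.
\item Put $q=Km$ and $b=Rq$. Let $\Psi$ be the list of Lemma~\ref{lem:pair} on $[b]$, and let $\Pi$ be the list of Lemma~\ref{lem:route} from $[b]$ to $[q]$. A \emph{type} is one of the $T$ pairs $\tau=(\psi,\pi)\in\Psi\times\Pi$. Define the partial maps
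\[
\phi_\tau(e)=b+1-\psi(e),\qquad \out_\tau(e)=\lceil\pi(e)/K\rceil\in[m].
\]
\item For each $u<u'$ in $[N]$, use Lemma~\ref{lem:degrees} to assign to the $T$ types \emph{distinct} solutions $(t,t')$ of $tw_u+t'w_{u'}=\omega$ with $t,t'\ge3$.
\end{enumerate}

\noindent\hrulefill

Divide $x$ into $N$ \emph{blocks}, and each block into $b$ \emph{cells} of $\ell$ bits. Write $x_{u,e}$ for cell $e$ of block $u$. Set $z=0^m$.

For every $u<u'$, every type $\tau$ with assigned solution $(t,t')$, and every $e\in[b]$ at which both $\phi_\tau$ and $\out_\tau$ are defined, add
\[
g_t(x_{u,e})\cdot g_{t'}(x_{u',\phi_\tau(e)})
\]
to the coordinate $\out_\tau(e)$ of $z$. Output $z$.
\smallskip
\end{algorithm}

All objects in the algorithm other than $\Psi$ and $\Pi$ have constant size, so the construction is explicit. Each output bit is a sum of at most $\binom N2TRK$ products, and each product reads $2\ell$ bits. Since $\phi_\tau$ is injective, each cell occurs in at most $(N-1)T$ products. This proves the first part of Theorem~\ref{thm:cond}.

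\subsection{The Analysis}

Fix an affine source $X$, uniform on a coset of a subspace $V$ with $\dim V\ge\delta Nb\ell$. Order the cells $(u,e)$ lexicographically. Let $V_{u,e}$ consist of the vectors of $V$ that vanish on all cells before $(u,e)$. Let $U_{u,e}\subseteq\F_2^\ell$ be the projection of $V_{u,e}$ to the cell $(u,e)$. The kernel of this projection is the space attached to the next cell, or $\{0\}$ for the last cell. Therefore
\[
\sum_{u,e}\dim U_{u,e}=\dim V .
\]
Call a cell \emph{rich} if $\dim U_{u,e}\ge\delta\ell/2$. We first find blocks and a type that suit $X$.

\begin{claim}\label{clm:type}
There are blocks $u<u'$, a type $\tau$, and sets $M\subseteq[b]$ and $\Gamma\subseteq[m]$ such that:
\begin{enumerate}
\item for every $e\in M$, both $\phi_\tau(e)$ and $\out_\tau(e)$ are defined, and the cells $(u,e)$ and $(u',\phi_\tau(e))$ are rich;
\item $|\Gamma|\ge(1-\eps)m$, and each $j\in\Gamma$ equals $\out_\tau(e)$ for at least $K/2$ elements $e\in M$.
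\end{enumerate}
\end{claim}

\begin{proof}
The cells that are not rich contribute at most $\delta Nb\ell/2$ to $\dim V$. So at least $\delta Nb/2$ cells are rich. By the same averaging, at least $\delta N/4\ge2$ blocks have at least $\delta b/4$ rich cells each. Let $u<u'$ be two such blocks, and let $I,I'\subseteq[b]$ index their rich cells.

Apply Lemma~\ref{lem:pair} to $I$ and $J=\{b+1-e:e\in I'\}$. It gives $\psi\in\Psi$ such that $M_0=\{e\in I:\psi(e)\in J\}$ has at least $\gamma b$ elements. Lemma~\ref{lem:route} then gives $\pi\in\Pi$ with $|\pi(M_0)|\ge(1-\eps/2)q$. Take $\tau=(\psi,\pi)$, and let $M$ be the part of $M_0$ on which $\pi$ is defined. The first property follows.

Divide $[q]$ into $m$ consecutive intervals of length $K$. Let $\Gamma$ index the intervals that contain at least $K/2$ points of $\pi(M)$. Each other interval contains more than $K/2$ of the at most $\eps Km/2$ points outside $\pi(M)$. So there are at most $\eps m$ other intervals.
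\end{proof}

Fix these objects, write $\phi=\phi_\tau$ and $\out=\out_\tau$, and let $(t,t')$ be the solution assigned to $(u,u',\tau)$. Put $r=t+t'\le d$. Fix $\lambda\in\F_2^m$ and let
\[
p(x)=\langle\lambda,\Cond(x)\rangle,\qquad M_\lambda=\{e\in M:\lambda[\out(e)]=1\}.
\]
By Claim~\ref{clm:type},
\begin{equation}\label{eq:Mlambda}
|M_\lambda|\ge\frac K2\,|\supp(\lambda)\cap\Gamma| .
\end{equation}
Let $H=V_{u,1}$ and $H'=V_{u',1}$. These consist of the vectors of $V$ that vanish on all blocks before $u$ and before $u'$, respectively. For a vector $h$, write $h[u,e]$ for its restriction to the cell $(u,e)$.

The next claim shows that differentiating along $H$ and $H'$ erases all other blocks and types.

\begin{claim}\label{clm:select}
For all $h_1,\dots,h_t\in H$, all $h'_1,\dots,h'_{t'}\in H'$, and all $x$,
\begin{multline*}
D_{h_1}\cdots D_{h_t}D_{h'_1}\cdots D_{h'_{t'}}\,p(x)\\
=\sum_e\lambda[\out(e)]\;\partial g_t\bigl(h_1[u,e],\dots,h_t[u,e]\bigr)\;
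\partial g_{t'}\bigl(h'_1[u',\phi(e)],\dots,h'_{t'}[u',\phi(e)]\bigr),
\end{multline*}
where $e$ ranges over the common domain of $\phi$ and $\out$.
\end{claim}

\begin{proof}
Give each variable in block $v$ the weight $w_v$, and let the weight of a monomial be the sum of the weights of its variables. Every monomial $x_A$ of every product in Algorithm~\ref{alg:cond} has weight exactly $\omega$.

Expand the derivative of $x_A$ by Lemma~\ref{lem:monomial}, and consider a nonzero term. In it, each of the $r$ directions is evaluated at one or more variables of $A$, and different directions use different variables. Choose one variable for each direction. The variable chosen for $h_l$ lies in block $u$ or later, because $h_l$ vanishes on earlier blocks. Likewise, the variable chosen for $h'_l$ lies in block $u'$ or later. Since the weights increase with the block,
\[
\omega=\text{weight of }x_A\ \ge\ \text{weight of the chosen variables}\ \ge\ tw_u+t'w_{u'}=\omega .
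\]
Both inequalities are therefore equalities. The weights are positive, so $A$ has no variables besides the chosen ones. The weights are strictly increasing, so the variables of the $h_l$ lie in block $u$ and those of the $h'_l$ lie in block $u'$.

Thus $x_A$ has degree $t$ in block $u$ and degree $t'$ in block $u'$. Different types for $(u,u')$ have different solutions, so $x_A$ comes from a product of $(u,u',\tau)$. For such a product, the terms that can be nonzero match the $h_l$ bijectively to the variables in block $u$, and the $h'_l$ bijectively to those in block $u'$. By Lemma~\ref{lem:monomial}, these terms sum to the product of $\partial g_t$ and $\partial g_{t'}$ displayed above.
\end{proof}

For now fix $h_2,\dots,h_t$ and $h'_2,\dots,h'_{t'}$. Define linear forms on $\F_2^\ell$ by
\[
a_e(\cdot)=\partial g_t\bigl(\cdot,h_2[u,e],\dots,h_t[u,e]\bigr),\qquad
a'_e(\cdot)=\partial g_{t'}\bigl(\cdot,h'_2[u',\phi(e)],\dots,h'_{t'}[u',\phi(e)]\bigr).
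\]
The derivative in Claim~\ref{clm:select} is then the bilinear form on $H\times H'$ given by
\[
B(h_1,h'_1)=\sum_e\lambda[\out(e)]\;a_e\bigl(h_1[u,e]\bigr)\,a'_e\bigl(h'_1[u',\phi(e)]\bigr).
\]
For $e\in M_\lambda$, let $\xi_e\in\{0,1\}$ indicate that $a_e$ is nonzero on $U_{u,e}$. Let $\xi'_e$ indicate that $a'_e$ is nonzero on $U_{u',\phi(e)}$.

\begin{claim}\label{clm:rank}
The rank of $B$ is at least $\sum_{e\in M_\lambda}\xi_e\xi'_e$.
\end{claim}

\begin{proof}
Let $Q=\{e\in M_\lambda:\xi_e=\xi'_e=1\}$. For each $e\in Q$, choose $v_e\in V_{u,e}\subseteq H$ with $a_e(v_e[u,e])=1$. Also choose $v'_e\in V_{u',\phi(e)}\subseteq H'$ with $a'_e(v'_e[u',\phi(e)])=1$.

Let $e_1,e_2\in Q$, and suppose the term with index $e$ in $B(v_{e_1},v'_{e_2})$ is nonzero. Then $v_{e_1}[u,e]\ne0$, which forces $e\ge e_1$. Also $v'_{e_2}[u',\phi(e)]\ne0$, which forces $\phi(e)\ge\phi(e_2)$. As $\phi$ is strictly decreasing, the latter means $e\le e_2$.

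Hence $B(v_{e_1},v'_{e_2})=0$ when $e_1>e_2$. When $e_1=e_2$, only the term $e=e_1$ can be nonzero, and it equals $1$. So the matrix $\bigl(B(v_{e_1},v'_{e_2})\bigr)_{e_1,e_2\in Q}$ is triangular with ones on the diagonal.
\end{proof}

Now let $h_2,\dots,h_t\in H$ and $h'_2,\dots,h'_{t'}\in H'$ be independent and uniform.

\begin{claim}\label{clm:prob}
We have $\E\,2^{-\sum_{e\in M_\lambda}\xi_e\xi'_e}\le(1-2^{-r-1})^{|M_\lambda|}$.
\end{claim}

\begin{proof}
Fix $e\in M_\lambda$ and put $U=U_{u,e}$. Condition on the values of $h_2,\dots,h_t$ on all cells before $(u,e)$. This determines $\xi_{e_0}$ for all $e_0<e$. The vectors $h_l$ are now independent and uniform on cosets of $V_{u,e}$. So $h_l[u,e]=c_l+y_l$, where the $c_l$ are fixed and the $y_l$ are independent and uniform in $U$.

The cell is rich. By Lemma~\ref{lem:inner} there is $z\in U$ such that $\partial g_t(z,\cdot,\dots,\cdot)$ is not identically zero on $U^{t-1}$. Consider
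\[
a_e(z)=\partial g_t(z,c_2+y_2,\dots,c_t+y_t)
\]
as a multilinear polynomial in the coordinates of $y_2,\dots,y_t$ with respect to a basis of $U$. It has degree at most $t-1$, and its part of degree $t-1$ is the nonzero form $\partial g_t(z,y_2,\dots,y_t)$. So it equals $1$ with probability at least $2^{-(t-1)}$. In particular,
\[
\Pr[\xi_e=1\mid(\xi_{e_0})_{e_0<e}]\ge2^{-t}.
\]
The same argument in block $u'$ gives
\[
\Pr[\xi'_e=1\mid(\xi'_{e_0})_{\phi(e_0)<\phi(e)}]\ge2^{-t'}.
\]

The families $(\xi_e)$ and $(\xi'_e)$ depend on disjoint sets of directions, so they are independent. Fix the second family and reveal the first in increasing order of $e$. Each index with $\xi'_e=1$ contributes a factor of at most $1-2^{-t-1}$ to the expectation. Then reveal the second family in increasing order of $\phi(e)$. This gives
\[
\E\,2^{-\sum\xi_e\xi'_e}\le\E\,(1-2^{-t-1})^{\sum\xi'_e}\le\bigl(1-2^{-t-1}2^{-t'}\bigr)^{|M_\lambda|}.\qedhere
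\]
\end{proof}

We can now finish the analysis.

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
The first part was shown after Algorithm~\ref{alg:cond}. For the second, note that the set $\Gamma$ of Claim~\ref{clm:type} does not depend on $\lambda$. Apply Lemma~\ref{lem:cs} with $t$ copies of $H$ and $t'$ copies of $H'$, and average first over $h_1$ and $h'_1$. Claims~\ref{clm:select}, \ref{clm:rank} and~\ref{clm:prob} give
\[
\bias_X(p)^{2^r}\le\E\,2^{-\operatorname{rank}B}\le\exp\bigl(-2^{-r-1}|M_\lambda|\bigr).
\]
Using $r\le d$, inequality \eqref{eq:Mlambda}, and the choice of $K$, we obtain
\[
\bias_X(p)\le\exp\bigl(-2^{-2d-2}K\,|\supp(\lambda)\cap\Gamma|\bigr)\le\eps^{|\supp(\lambda)\cap\Gamma|}.
\]

For the third part, keep only the output coordinates in $\Gamma$ and apply Fourier inversion:
\[
\Pr[\Cond(X)=y]\le2^{-|\Gamma|}\sum_{\supp(\lambda)\subseteq\Gamma}\eps^{|\supp(\lambda)|}
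=\Bigl(\frac{1+\eps}2\Bigr)^{|\Gamma|}.
\]
Since $\log_2(1+\eps)\le2\eps$, this is at most $2^{-(1-2\eps)(1-\eps)m}\le2^{-(1-3\eps)m}$.
\end{proof}

\subsection{Affine Extractors of Linear Circuit Size}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We may assume $\delta\le1$. Take $\kappa$ and $\Enc$ from Theorem~\ref{thm:spielman}. Take $\Cond$ from Theorem~\ref{thm:cond} with rate $\delta/2$ and $\eps=\kappa/2$. Given $n$, put $m=\lfloor n/L\rfloor$ and discard the last $n-Lm<L$ input bits. For large $n$, an affine source of entropy at least $\delta n$ projects to an affine source $X$ of entropy at least $\delta Lm/2$.

Let $\Ext(x)$ be the first $m'=\lfloor\kappa m/2\rfloor$ bits of $\Enc^{\mathsf T}\Cond(x)$. The map $\Cond$ has linear circuit size because it is local. The transpose $\Enc^{\mathsf T}$ is computed by reversing the wires of the XOR circuit for $\Enc$, so it has linear size as well.

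Every nonzero parity of $\Ext(X)$ equals $\langle\lambda,\Cond(X)\rangle$ for some nonzero codeword $\lambda$. Such a $\lambda$ has at least $(\kappa-\eps)m=\kappa m/2$ nonzero coordinates in $\Gamma$. As $\eps\le1/2$, the parity has bias at most $2^{-\kappa m/2}$. Therefore $\Ext(X)$ is within distance $2^{m'/2}2^{-\kappa m/2}\le2^{-\kappa m/4}$ of uniform.
\end{proof}

\section{CNF Hardness for Read-Once Linear Branching Programs}\label{sec:cnf}

The hard function tests membership in the graph of the condenser. Take $\Cond$ and $L$ from Theorem~\ref{thm:cond} with $\delta=1/4$ and $\eps=1/12$. Given $n$, put $m=\lfloor n/(L+1)\rfloor$. Write an input as $(x,y,x')$, where $x\in\F_2^{Lm}$, $y\in\F_2^m$, and $x'$ consists of the at most $L$ remaining bits. Define
\[
f_n(x,y,x')=1\iff\Cond(x)=y .
\]
This is a conjunction of $m$ equations. Each involves a constant number of variables, and each variable occurs in a constant number of them. Writing every equation as a CNF gives an explicit formula of constant width in which each variable occurs a constant number of times. The set $F=f_n^{-1}(1)$ has density exactly $2^{-m}$.

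\begin{lemma}\label{lem:spread}
For all sufficiently large $n$, the uniform distribution $Z$ on $F$ is $2^{m/4}$-spread.
\end{lemma}

\begin{proof}
Let $W$ be an affine subspace of codimension $r\le\lceil n/2\rceil$. Partition $W$ according to the value of $(y,x')$. Each nonempty part is an affine subspace in the variables $x$, of dimension at least $Lm-r$. We have $r\le(L+1)(m+1)/2$ and $L\ge8$, so this dimension is at least $Lm/4$ for large $m$.

By the third part of Theorem~\ref{thm:cond}, the equation $\Cond(x)=y$ holds on at most a $2^{-3m/4}$ fraction of each part. Hence
\[
\Pr[Z\in W]=\frac{|F\cap W|}{|F|}\le\frac{2^{-3m/4}\,2^{n-r}}{2^{n-m}}=2^{m/4}\,2^{-r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $P$ be an $\ROLBP$ of size $s$ that accepts at least an $\eta$ fraction of $F$. By Theorem~\ref{thm:criterion} and Lemma~\ref{lem:spread},
\[
\eta^2\le2^{m/2}(s+1)\Pr[P(U_n)=1].
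\]
Since $|F|=2^{n-m}$, this says that
\[
\frac{|P^{-1}(1)|}{|F|}\ge\frac{\eta^2\,2^{m/2}}{s+1}.
\]
Put $c=1/(10(L+1))$, so that $m\ge10cn-1$. If $s\le2^{cn}$ and $\eta\ge2^{-cn}$, the right side is at least $2^{2cn-3/2}$. For large $n$ this is at least $2^{cn}$, which proves the second assertion. A program computing $f_n$ has $\eta=1$ and $|P^{-1}(1)|=|F|$, so its size must exceed $2^{cn}$.
\end{proof}

\section{Open Problems}\label{sec:open}

The main remaining question is average-case hardness for general $\ROLBP$s under the uniform distribution. Theorem~\ref{thm:criterion} is informative only for programs that accept a very small fraction of inputs, so another argument seems necessary.

A second question is whether some explicit function requires size $2^{n-o(n)}$. A $C$-spread source has support of size at least $2^{n/2}/C$, so our criterion cannot go beyond $2^{n/2}$. Reaching that limit would follow from explicit sets of size $2^{n/2-o(n)}$ that meet every $\lceil n/2\rceil$-dimensional affine subspace in $2^{o(n)}$ points.

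Finally, identity \eqref{eq:uniform} uses both determinism and the independence of the queries. It would be interesting to handle nondeterministic $\ROLBP$s, or linear branching programs that make $(1+\gamma)n$ arbitrary queries on each path.

\end{document}
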